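\documentclass[a4paper,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[left=1in,right=1in,top=1.1in,bottom=1.1in]{geometry}
\usepackage{mathtools,amssymb,enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{setting}{Setting}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\trdeg}{trdeg}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}

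\title{Resonant degree growth and invariant fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be a polynomial self-map of $\bA^d$ with nonconstant Jacobian determinant, in characteristic zero. We prove that either $f$ preserves a fibration, or
\[
\lambda_1(f)^n\leq\deg(f^n)\leq C\lambda_1(f)^n,
\]
where $C$ depends only on $d$ and $\deg f$. No gap between dynamical degrees is assumed. The fibration dichotomy of Favre--Jonsson for the plane thus holds for these maps in every dimension, and one sufficiently large degree drop already forces a fibration. We prove the dichotomy more generally for dominant rational maps with finitely many destabilizing and infinitely many critical hypersurfaces. The proofs rest on two estimates valid for every dominant rational map that preserves no fibration: a lower bound for the canonical class of the graph of an iterate, and a lower bound for the degree of the reduced critical locus.
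\end{abstract}

\maketitle

\section{Introduction}

Once the exponential term is removed from the degree sequence of a rational map, what is left grows at most polynomially. This was recently proved by Hu \cite[Theorem~1.1]{Hu26}. One would like to know what a polynomial factor means geometrically. In dimension two it signals an invariant fibration, by Gizatullin \cite{Giz80} and Diller--Favre \cite{DF01} for birational maps, and by Favre--Jonsson \cite[Theorem~C]{FJ11} for polynomial maps. In any dimension such a factor can occur only in the resonant case $\lambda_1^2=\lambda_2$ \cite{BFJ08,DF21,Hu26}, which is exactly where the spectral gap coming from the Hodge index theorem closes. We show that ramification can take the place of this gap.

\begin{setting}
Let $\bk$ be an algebraically closed field of characteristic zero, let $X$ be a smooth projective variety of dimension $d\geq2$ over $\bk$ with a very ample divisor $H$, and let $f\colon X\dashrightarrow X$ be a dominant rational map with indeterminacy locus $I(f)$.
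\end{setting}

If $p_n,q_n$ are the projections from a resolution of the graph of $f^n$, set
\[
\deg_i(f^n)\coloneqq\bigl((p_n^*H)^{d-i}\cdot(q_n^*H)^i\bigr),\qquad
\lambda_i(f)\coloneqq\lim_{n\to\infty}\deg_i(f^n)^{1/n};
\]
see \cite{DS05,Dang20}. For polynomial maps we take $X=\bP^d$ and $H$ a hyperplane, so that $\deg_1$ is the usual degree.

We say that $f$ \emph{preserves a fibration} if there are dominant rational maps $\pi\colon X\dashrightarrow W$ and $g\colon W\dashrightarrow W$ with $0<\dim W<d$ and $\pi\circ f=g\circ\pi$. Equivalently, there is a field $\bk\subseteq F\subseteq\bk(X)$ with $f^*F\subseteq F$ and $0<\trdeg_\bk F<d$. Otherwise $f$ is \emph{primitive}.

Our first main theorem concerns polynomial maps.

\begin{theorem}\label{thm:polynomial}
For all integers $d,e\geq2$ there is a constant $C_{d,e}$ with the following property. Let $f\colon\bA^d\to\bA^d$ be a polynomial map of degree at most $e$ whose Jacobian determinant is nonconstant. If $f$ is primitive, then
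\[
\lambda_1(f)^n\leq\deg_1(f^n)\leq C_{d,e}\,\lambda_1(f)^n,\qquad n\geq0.
\]
\end{theorem}

\begin{corollary}\label{cor:polynomial}
Let $f\colon\bA^d\to\bA^d$ be a dominant polynomial map of degree at most $e$. Assume that its Jacobian determinant is nonconstant, which is automatic if $\lambda_d(f)>\lambda_{d-1}(f)$.
\begin{enumerate}[label=\textnormal{(\arabic*)}]
\item If $\deg_1(f^n)/\lambda_1(f)^n$ is unbounded, then $f$ preserves a fibration.
\item The same holds if $\deg_1(f^{m+n})<C_{d,e}^{-2}\deg_1(f^m)\deg_1(f^n)$ for a single pair $(m,n)$.
\item If $f$ is primitive, then $\deg_i(f^n)\asymp\lambda_i(f)^n$ for every $i$ such that $\lambda_i(f)=\lambda_1(f)^i$.
\end{enumerate}
In particular, a polynomial map with $\lambda_d(f)=\lambda_1(f)^d>1$ either preserves a fibration or has purely exponential degree growth in every codimension.
\end{corollary}

To state the result for rational maps, we use the word \emph{hypersurface} for a prime divisor of $X$. Let $\Crit(f^n)$ be the reduced union of the hypersurfaces at whose generic point $f^n$ is not \'etale. A hypersurface is \emph{critical} if it lies in $\Crit(f^n)$ for some $n\geq1$. It is \emph{destabilizing} if the forward orbit of its generic point reaches $I(f)$.

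\begin{theorem}\label{thm:rational}
Suppose that $f$ has only finitely many destabilizing hypersurfaces and infinitely many critical hypersurfaces. If $f$ is primitive, then
\[
\deg_1(f^n)\asymp\lambda_1(f)^n.
\]
\end{theorem}

The first hypothesis holds for every dominant endomorphism of a smooth quasi-projective variety $U$, on any smooth projective compactification, because a destabilizing hypersurface must lie in the boundary. The second says that the iterates of $f$ are not all \'etale on one dense open set.

For endomorphisms we obtain an estimate that is uniform over all morphisms from $U$ to projective spaces. For a rational map $g\colon X\dashrightarrow\bP^r$, let $\deg g$ be the $H$-degree of the linear system without fixed part that defines $g$.

\begin{theorem}\label{thm:uniform}
Suppose that $f$ restricts to an endomorphism of a dense open set $U\subseteq X$, is primitive, and has infinitely many critical hypersurfaces. Then there is $C>1$ such that for every morphism $g\colon U\to\bP^r$, with $r$ arbitrary, and every $n\geq0$,
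\[
C^{-1}\lambda_1(f)^n\deg g\leq\deg(g\circ f^n)\leq C\lambda_1(f)^n\deg g.
\]
If $f|_U$ is quasi-finite, this holds for all rational maps $g$.
\end{theorem}

For $U=\bA^d$, this gives $\deg(P\circ f^n)\asymp\lambda_1(f)^n\deg P$ with constants independent of both $n$ and the polynomial $P$.

\begin{remark}
When $\lambda_1^2>\lambda_2$, purely exponential growth, together with an asymptotic formula, is due to Boucksom--Favre--Jonsson \cite{BFJ08} for surfaces, to Dang--Favre \cite[Theorem~1]{DF21} in all dimensions, and to Hu \cite[Theorem~1.5]{Hu26} in all codimensions and characteristics. The introduction of \cite{DF21} lists three classes in which the resonant case is understood: birational surface maps, polynomial maps of the plane, and monomial maps \cite{Lin12,FW12}. For $d=2$ and $\lambda_1>1$, Corollary~\ref{cor:polynomial} recovers the fibration in \cite[Theorem~C]{FJ11}, though not the normal forms given there. For endomorphisms of projective varieties, invariant fibrations are obtained from the equivariant minimal model program; see \cite{MZ23}.

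For the primitive maps in Theorems~\ref{thm:polynomial} and~\ref{thm:rational}, our results answer all three parts of \cite[Question~5.10]{Hu26} in codimension one, and they show that the exponent in \cite[Conjecture~2]{Silverman14} is zero. We do not settle these questions for arbitrary rational maps; see \S\ref{subsec:sharpness}.
\end{remark}

All of the above follows from two estimates that hold for every primitive map, with no assumption on its indeterminacy.

\begin{theorem}\label{thm:canonical}
Suppose that $f$ is primitive. There is $C>0$, depending only on $X$, $H$ and an upper bound for $\deg_1(f)$, such that for every $m\geq1$, every smooth projective resolution $Y$ of the graph of $f^m$, and every $\epsilon>0$, the class
\[
K_Y+\epsilon\,p_m^*H+\frac{C}{\epsilon^{d-1}}\,\frac{q_m^*H}{\deg_1(f^m)}
\]
is pseudo-effective.
\end{theorem}

\begin{theorem}\label{thm:critical}
Suppose that $f$ is primitive and has infinitely many critical hypersurfaces. Then there is $L\geq1$ such that
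\[
\deg_1(f^n)\asymp1+\sum_{j=0}^{L}\bigl(\Crit(f^{n+j})\cdot H^{d-1}\bigr).
\]
\end{theorem}

Theorem~\ref{thm:critical} says that singularities, counted without multiplicity, determine the order of degree growth. Halburd's method \cite{Halburd17,Takenawa26} computes degrees from singularities when their patterns are known explicitly. Theorem~\ref{thm:canonical} also has an arithmetic consequence: Vojta's conjecture implies the Kawaguchi--Silverman equality along generic orbits of primitive polynomial maps with infinitely many critical hypersurfaces (Corollary~\ref{cor:Vojta}).

\begin{remark}
Here is an outline of the proofs. Let $N$ be a nef class with $f^*N\leq\kappa N$. The rational curves of $N$-degree at most $\kappa^j\beta$ define a quotient of $X$, and $f$ carries the $j$-th quotient to the $(j+1)$-st. Their dimensions can drop only $d$ times. For primitive $f$, a single rational curve of small degree through a generic point therefore makes $X$ chain connected by curves of small degree, which bounds the volume of $N$. Bend-and-break turns this into Theorem~\ref{thm:canonical}. Logarithmic forms give Theorem~\ref{thm:critical}. By the ramification formula, the image under $f^n$ of a general curve then has canonical degree at most about $-\deg_1(f^n)$ on a resolution of the graph of $f^m$, uniformly in $m$. Intersecting this curve with the class in Theorem~\ref{thm:canonical} shows that the degrees are supermultiplicative up to a constant.

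The quotient by chains of curves and the volume bound are due to Campana \cite{Campana92} and Koll\'ar--Miyaoka--Mori \cite{KMM92}. Producing functions from logarithmic forms goes back to Jouanolou \cite{Jouanolou78}, and was used in dynamics by Cantat \cite{Cantat10}. In the plane, the role of the canonical class is played by the thinness of valuations in \cite{FJ11}, where rational pencils arise from valuations of zero skewness and negative thinness.
\end{remark}

We prove Theorem~\ref{thm:canonical} in \S\ref{sec:curves} and Theorem~\ref{thm:critical} in \S\ref{sec:critical}. The results on degree growth are deduced in \S\ref{sec:growth}. In \S\ref{sec:further} we treat heights and discuss the hypotheses.

\section{Rational curves and the canonical class}\label{sec:curves}

\subsection{Classes on models}

A \emph{model} is a smooth projective variety with a birational morphism to $X$. A \emph{class} is a numerical $\bR$-divisor class on a model, identified with its pullbacks to higher models. We write $D\leq D'$ if $D'-D$ is pseudo-effective, and set $\deg D\coloneqq(D\cdot H^{d-1})$. If $D$ is a class on $Y$, then $f^*D$ is its pullback to a model $Y'$ for which $f$ lifts to a morphism $Y'\to Y$. This operation preserves nefness and the order $\leq$, and its $n$-th power is $f^{n*}\coloneqq(f^n)^*$. Put
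\[
H_n\coloneqq f^{n*}H,\qquad\delta_n\coloneqq\deg H_n=\deg_1(f^n),\qquad\lambda\coloneqq\lambda_1(f).
\]
Siu's inequality \cite[Theorem~2.2.15]{Lazarsfeld} says that for $A$ nef and big and $N$ nef,
\begin{equation}\label{eq:Siu}
N\leq d\,\frac{(N\cdot A^{d-1})}{(A^d)}\,A.
\end{equation}
With $C_0\coloneqq d/(H^d)$, it follows that every nef class $N$ satisfies
\begin{equation}\label{eq:submult}
N\leq C_0\deg(N)\,H,\qquad\deg f^{n*}N\leq C_0\,\delta_n\deg N.
\end{equation}
In particular $(C_0\delta_n)$ is submultiplicative, so $\delta_n\geq C_0^{-1}\lambda^n$. We fix $\Lambda\geq\max\{1,C_0\delta_1\}$. Then $H_{n+1}\leq\Lambda H_n$ and $\delta_{n+1}\leq\Lambda\delta_n$ for all $n\geq0$.

\subsection{Chains of rational curves}

Fix an algebraically closed field $\bU$ of infinite transcendence degree over $\bk$, and let $G\coloneqq\Aut(\bU/\bk)$. A point of $X(\bU)$ is \emph{generic} if it lies on no proper closed subset defined over $\bk$. The group $G$ permutes the generic points transitively. They lift uniquely to every model, and $f$ is \'etale at them and maps them to generic points.

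Call an integral curve $\Gamma\subseteq X_\bU$ \emph{generic} if it contains a generic point. The generic points are then dense in $\Gamma$, and every element of $\bk(X)$ restricts to a rational function on $\Gamma$. We intersect $\Gamma$ with classes by taking strict transforms. A pseudo-effective class has nonnegative degree on $\Gamma$, since it is a limit of classes of effective divisors defined over $\bk$.

Let $\cR$ be a nonempty $G$-stable set of generic rational curves. Let $F(\cR)\subseteq\bk(X)$ be the field of functions that are constant on every member of $\cR$. It is algebraically closed in $\bk(X)$ and different from $\bk(X)$, so
\[
\trdeg_\bk F(\cR)\leq d-1.
\]
The next lemma is a form of the results of \cite{Campana92,KMM92}. We include a proof because $\cR$ need not be a single algebraic family.

\begin{lemma}\label{lem:chains}
Suppose that $F(\cR)=\bk$. Let $N$ be a nef class with $(N\cdot\Gamma)\leq\beta$ for all $\Gamma\in\cR$. Then $(N^d)^{1/d}\leq d\beta$.
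\end{lemma}

\begin{proof}
\emph{Step 1: a chain of length at most $d$.}
Fix a generic point $x_0$, and let $k_1\subseteq\bU$ be the algebraic closure of $\bk(x_0)$. We construct generic points $x_1,x_2,\ldots$ as follows. Let $V_j$ be the smallest closed subvariety defined over $k_1$ that contains $x_j$. Suppose that some $\Gamma_{j+1}\in\cR$ passes through $x_j$ and is not contained in $V_j$. Choose $x_{j+1}\in\Gamma_{j+1}$ generic over a finitely generated extension of $k_1(x_j)$ over which $\Gamma_{j+1}$ is defined. Then $V_{j+1}\supseteq\Gamma_{j+1}\cup V_j$, so $\dim V_{j+1}>\dim V_j$.

The process stops at some $\ell\leq d$. Put $V\coloneqq V_\ell$. Every member of $\cR$ through $x_\ell$ lies in $V$. By $G$-stability, the same holds at every point of $V$ that is generic in $V$ over $k_1$.

\emph{Step 2: if $\Gamma\in\cR$ meets $V$ at a generic point $y$ of $X$, then $\Gamma\subseteq V$.}
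Let $T$ be the smallest closed $\bk$-subvariety of $X\times\mathrm{Chow}(X)$ containing $(y,[\Gamma])$. The projection $\rho\colon T\to X$ is dominant, hence flat on a dense open set $T^\circ$ defined over $\bk$, and $(y,[\Gamma])\in T^\circ$. Let $T'$ be an irreducible component of $T^\circ\cap\rho^{-1}(V)$ through this point. It is defined over $k_1$ and dominates $V$ by flatness.

Let $(y',z')$ be generic in $T'$ over $k_1$. It specializes to $(y,[\Gamma])$, so it is generic in $T$ over $\bk$, and hence $G$-conjugate to $(y,[\Gamma])$. Thus $z'=[\Gamma']$ for a curve $\Gamma'\in\cR$ through $y'$. By Step~1, $\Gamma'\subseteq V$. Being contained in $V$ is a closed condition defined over $k_1$, so $\Gamma\subseteq V$.

\emph{Step 3: $V=X$.}
Let $\sim$ be the equivalence relation on generic points generated by lying on a common member of $\cR$. Let $V(x)$ be the Zariski closure of the class of $x$. Step~2 gives $V(x_0)\subseteq V$. The conjugates of $x_\ell$ over $k_1$ are equivalent to $x_0$ and dense in $V$, so $V(x_0)=V$.

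We have $\tau V(x)=V(\tau x)$ for $\tau\in G$. The Chow point of $V$ is therefore fixed by $\Aut(\bU/\bk(x_0))$, and so equals $\Phi(x_0)$ for a rational map $\Phi\colon X\dashrightarrow\mathrm{Chow}(X)$ defined over $\bk$. By conjugation, $\Phi(x)=[V(x)]$ for all generic $x$. Hence $\Phi$ is constant on each member of $\cR$. Since $F(\cR)=\bk$, the map $\Phi$ is constant, and $V$ is defined over $\bk$. As $V$ contains a generic point, $V=X$.

\emph{Step 4: the volume bound.}
Let $Y$ be a model carrying $N$. The strict transforms of $\Gamma_1,\ldots,\Gamma_\ell$ in $Y_\bU$ are free, because they contain generic points \cite[II.3.10--3.11]{Kollar96}. A chain of free rational curves can be smoothed while one point is kept fixed \cite[II.7.6]{Kollar96}. Therefore $x_\ell$ lies in the closure of the union of the images of the morphisms
\[
u\colon\bP^1\to Y_\bU,\qquad u(0)=x_0,\qquad u_*[\bP^1]\equiv\Gamma_1+\dots+\Gamma_\ell.
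\]
This closure is defined over $k_1$, so by Step~3 it is all of $Y_\bU$. Each such $u$ has $\deg u^*N\leq d\beta$.

Suppose that $d\beta<s<(N^d)^{1/d}$. Choose an ample $\bQ$-class $N'$ so close to $N$ that $\deg u^*N'<s<(N'^d)^{1/d}$. Counting sections gives an effective $\bQ$-divisor $D\equiv N'$ on $Y_\bU$ of multiplicity at least $s$ at $x_0$. Its support must contain the image of every $u$, which is impossible.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:canonical}}

We use two theorems on a smooth projective variety $Y$ of dimension $d$.
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item A class that is not pseudo-effective has negative degree on the image of a general complete intersection curve of very ample divisors on some birational model over $Y$ \cite{BDPP13}, \cite[Theorem~11.4.15]{Lazarsfeld}.
\item If $N$ is a nef $\bR$-divisor and $\Sigma\subseteq Y$ is an integral curve with $(K_Y\cdot\Sigma)<0$, then through every point of $\Sigma$ there is a rational curve $\Gamma$ with $(N\cdot\Gamma)\leq2d\,(N\cdot\Sigma)/(-K_Y\cdot\Sigma)$ \cite{MM86}, \cite[Theorem~II.5.8]{Kollar96}.
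\end{enumerate}

\begin{proposition}\label{prop:curves}
Suppose that $f$ is primitive. Let $N$ be a nef and big class on a model $Y$ such that $f^*N\leq\kappa N$, where $\kappa\geq1$. Then every generic rational curve $\Gamma$ satisfies
\begin{equation}\label{eq:curve-bound}
(N\cdot\Gamma)\geq\frac{(N^d)^{1/d}}{d\,\kappa^{d-1}},
\end{equation}
and
\begin{equation}\label{eq:adjoint}
K_Y+\frac{2d^2\kappa^{d-1}}{(N^d)^{1/d}}\,N\geq0.
\end{equation}
\end{proposition}

\begin{proof}
Put $\beta\coloneqq(N\cdot\Gamma)$. For $j\geq0$, let $\cR_j$ be the set of generic rational curves of $N$-degree at most $\kappa^j\beta$. It is nonempty and $G$-stable. Set $F_j\coloneqq F(\cR_j)$. If $\Gamma'\in\cR_j$, then $f(\Gamma')$ is a generic rational curve, and
\[
(N\cdot f(\Gamma'))\leq(f^*N\cdot\Gamma')\leq\kappa\,(N\cdot\Gamma').
\]
Thus $f$ maps $\cR_j$ into $\cR_{j+1}$. Since also $\cR_j\subseteq\cR_{j+1}$, we get
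\[
F_{j+1}\subseteq F_j,\qquad f^*F_{j+1}\subseteq F_j.
\]
Suppose that $F_{d-1}\neq\bk$. Then the $d$ fields $F_0,\ldots,F_{d-1}$ have transcendence degrees in $\{1,\ldots,d-1\}$, so two consecutive ones have the same transcendence degree. Both are algebraically closed in $\bk(X)$, so they coincide. The resulting field is stable under $f^*$, contrary to primitivity. Hence $F_{d-1}=\bk$, and Lemma~\ref{lem:chains} gives \eqref{eq:curve-bound}.

Let $t$ be the coefficient of $N$ in \eqref{eq:adjoint}. If $K_Y+tN$ is not pseudo-effective, then (a) gives a curve $\Sigma\subseteq Y_\bU$ through a generic point with $0\leq t\,(N\cdot\Sigma)<(-K_Y\cdot\Sigma)$. By (b), there is a generic rational curve of $N$-degree less than $2d/t$. This contradicts \eqref{eq:curve-bound}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:canonical}]
Put $a\coloneqq2d^2\Lambda^{d-1}$ and
\[
N\coloneqq H+\frac{(a/\epsilon)^d}{\delta_m}\,H_m.
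\]
Then $f^*N\leq\Lambda N$, and expanding $(N^d)$ gives $(N^d)\geq(a/\epsilon)^d$. By \eqref{eq:adjoint}, the class $K_Y+\epsilon N$ is pseudo-effective. This is the assertion with $C=a^d$.
\end{proof}

\section{The degree of the critical locus}\label{sec:critical}

For a nonconstant $\phi\in\bk(X)$, let $N_\phi$ be the pullback of the class of a point under $\phi\colon X\dashrightarrow\bP^1$. It is nef, and $\deg\phi=\deg N_\phi$ is the degree of the polar divisor of $\phi$ on $X$. Moreover $f^{n*}N_\phi=N_{\phi\circ f^n}$. We first check that for a primitive map, one function detects the growth of degrees.

\begin{lemma}\label{lem:one-function}
Suppose that $f$ is primitive, and let $\phi\in\bk(X)$ be nonconstant. Then
\[
\delta_n\leq C\deg(\phi\circ f^n),\qquad n\geq0,
\]
where $C$ depends only on $X$, $H$, $\Lambda$ and an upper bound for $\deg\phi$.
\end{lemma}

\begin{proof}
Let $r\geq1$ be minimal such that $\phi\circ f^r$ is algebraic over $\bk(\phi,\ldots,\phi\circ f^{r-1})$. The algebraic closure of this field in $\bk(X)$ is stable under $f^*$ and has transcendence degree $r$. So $r=d$, and the nef class $A\coloneqq\sum_{j<d}f^{j*}N_\phi$ has $(A^d)\geq1$.

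By \eqref{eq:submult}, the number $(H\cdot A^{d-1})$ is bounded in terms of the stated data. Hence $H\leq C'A$ by \eqref{eq:Siu}. Applying $f^{n*}$ and using \eqref{eq:submult} again, we get
\[
\delta_n\leq C'\sum_{j<d}\deg f^{j*}N_{\phi\circ f^n}\leq C'C_0\Bigl(\sum_{j<d}\delta_j\Bigr)\deg(\phi\circ f^n).\qedhere
\]
\end{proof}

Write $h^{1,1}\coloneqq\dim H^1(X,\Omega_X^1)$.

\begin{proposition}\label{prop:SMT}
Suppose that $f$ is primitive. Let $D$ be a reduced divisor on $X$ with more than $d+h^{1,1}$ components. Let $D_n$ be the reduced union of the hypersurfaces whose generic point is mapped into $D$ by $f^n$. Then
\[
\delta_n\leq C(1+\deg D_n),\qquad n\geq0,
\]
where $C$ depends only on $X$, $H$, $\Lambda$ and an upper bound for $\deg D$.
\end{proposition}

\begin{proof}
Write $D=\sum E_i$. Let $\pi\colon Y\to X$ be a log resolution that is an isomorphism outside $D$, and let $\Delta$ be the reduced preimage of $D$. Suppose that $\sum a_ic_1(E_i)=0$ in $H^1(X,\Omega^1_X)$, with $a_i\in\bk$. By the residue exact sequence, $\sum a_i\pi^*E_i$ is the residue of a global section of $\Omega^1_Y(\log\Delta)$. Consequently
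\[
\dim H^0\bigl(Y,\Omega^1_Y(\log\Delta)\bigr)>d.
\]
In this space choose a maximal family $\omega_1,\ldots,\omega_r$ that is linearly independent over $\bk(X)$. Then $r\leq d$, so there is a section $\omega_0$ outside its $\bk$-span. Write $\omega_0=\sum\phi_i\omega_i$ with $\phi_i\in\bk(X)$. After renumbering, $\phi\coloneqq\phi_1$ is nonconstant. The logarithmic $r$-forms
\[
\eta\coloneqq\omega_1\wedge\omega_2\wedge\dots\wedge\omega_r,\qquad
\eta'\coloneqq\omega_0\wedge\omega_2\wedge\dots\wedge\omega_r
\]
are nonzero and satisfy $\eta'=\phi\eta$.

The lift $X\dashrightarrow Y$ of $f^n$ is defined in codimension one, and the pullback of a logarithmic form has at most simple poles. So the pullbacks $\eta_n$ and $\eta_n'$ are nonzero sections of $\Omega^r_X(D_n)$. Let $P_n$ be the polar divisor of $\phi\circ f^n$. As $\eta_n=(\phi\circ f^n)^{-1}\eta_n'$, the form $\eta_n$ is a section of $\Omega_X^r(D_n-P_n)$.

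Choose $a>0$ such that each $\Omega^r_X$ embeds in a direct sum of copies of $\cO_X(aH)$. Then $aH+D_n-P_n$ is linearly equivalent to an effective divisor, so
\[
\deg(\phi\circ f^n)\leq\deg D_n+a\,(H^d).
\]
The case $n=0$ bounds $\deg\phi$ in terms of $\deg D$. Now apply Lemma~\ref{lem:one-function}.
\end{proof}

We will use the following consequence of the chain rule. For a hypersurface $E$,
\begin{equation}\label{eq:chain-rule}
f^n(E)\subseteq\Crit(f^j)\quad\Longrightarrow\quad E\subseteq\Crit(f^n)\cup\Crit(f^{n+j}).
\end{equation}
Indeed, if $f^n$ is \'etale at the generic point of $E$, then it maps this point to the generic point of a component of $\Crit(f^j)$. There $f^j$ is defined and is not \'etale.

\begin{proof}[Proof of Theorem~\ref{thm:critical}]
Choose $L$ such that $D\coloneqq\bigcup_{j=1}^L\Crit(f^j)$ has more than $d+h^{1,1}$ components. By \eqref{eq:chain-rule}, $D_n\subseteq\bigcup_{j=0}^L\Crit(f^{n+j})$, and Proposition~\ref{prop:SMT} gives the upper bound for $\delta_n$.

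Conversely, choose $a>0$ with $K_X+aH\geq0$. The ramification formula gives
\begin{equation}\label{eq:crit-upper}
\deg\Crit(f^n)\leq\deg K_X-\deg f^{n*}K_X\leq\deg K_X+a\delta_n.
\end{equation}
Since $1\leq\delta_{n+j}\leq\Lambda^j\delta_n$, the lower bound for $\delta_n$ follows.
\end{proof}

\section{Degree growth of primitive maps}\label{sec:growth}

\subsection{Proof of Theorem~\ref{thm:rational}}

We keep track of constants for later use. In this subsection we assume that
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item $f$ is primitive;
\item $B$ is a reduced divisor on $X$ containing all destabilizing hypersurfaces;
\item $\Crit(f^L)$ has more than $d+h^{1,1}$ components.
\end{enumerate}
A constant is \emph{controlled} if it depends only on $X$, $H$, $\Lambda$, $L$ and $\deg B$.

If a hypersurface $E$ is not destabilizing, then $f$ is defined along the whole orbit of its generic point. The chain rule along this orbit gives
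\begin{equation}\label{eq:persist}
\Crit(f^j)\subseteq B\cup\Crit(f^n),\qquad j\leq n.
\end{equation}

\begin{lemma}\label{lem:negative}
There are controlled constants $c_1,C_1>0$ with the following property. Let $n$ be such that $\delta_n\geq C_1$. Let $Y\to X$ be a model that is an isomorphism over the generic point of $f^n(E)$ for every hypersurface $E\not\subseteq B$. Then
\[
\deg f^{n*}K_Y\leq-c_1\delta_n.
\]
\end{lemma}

\begin{proof}
Let $r_n$ be the total degree of the components of $\Crit(f^n)$ not contained in $B$. Apply Proposition~\ref{prop:SMT} to $D\coloneqq\Crit(f^L)$, whose degree is controlled by \eqref{eq:crit-upper}. For $n\geq L$, the relations \eqref{eq:chain-rule} and \eqref{eq:persist} give $D_{n-L}\subseteq B\cup\Crit(f^n)$. Since $\delta_n\leq\Lambda^L\delta_{n-L}$, we obtain
\[
\delta_n\leq C(1+r_n)
\]
with $C$ controlled. After enlarging $C$, this holds for $n<L$ as well.

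Let $g\colon X\dashrightarrow Y$ be the lift of $f^n$. By the assumption on $Y$, every hypersurface counted by $r_n$ appears in the ramification divisor $R_g\geq0$. Hence
\[
\deg f^{n*}K_Y=\deg K_X-\deg R_g\leq\deg K_X+1-\delta_n/C.
\]
Take $c_1\coloneqq1/(2C)$ and $C_1\coloneqq2C(|\deg K_X|+1)$.
\end{proof}

\begin{proposition}\label{prop:quantitative}
Under \textnormal{(i)--(iii)}, there is a controlled constant $C$ such that $\delta_n\leq C\lambda^n$ for all $n\geq0$.
\end{proposition}

\begin{proof}
Since $\lambda\geq1$, we may assume that $n\geq1$ and $\delta_n\geq C_1$. Let $m\geq1$, and choose a resolution $Y$ of the graph of $f^m$ that is isomorphic to $X$ over the domain of definition of $f^m$. If $E\not\subseteq B$, then the generic point of $f^n(E)$ has a well-defined forward orbit, so it lies in this domain. Thus Lemma~\ref{lem:negative} applies to $Y$.

Take the class of Theorem~\ref{thm:canonical} with $\epsilon=c_1/2$, pull it back by $f^n$, and take its degree. We get
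\[
0\leq-c_1\delta_n+\frac{c_1}{2}\,\delta_n+C_2\,\frac{\delta_{m+n}}{\delta_m}
\]
with $C_2$ controlled. Setting $c_2\coloneqq c_1/(2C_2)$, we have proved
\[
\delta_{m+n}\geq c_2\,\delta_n\,\delta_m,\qquad m\geq1.
\]
Hence $\delta_{(j+1)n}\geq(c_2\delta_n)^j\delta_n$ for all $j\geq1$. Taking $j$-th roots and letting $j\to\infty$ gives $\lambda^n\geq c_2\delta_n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rational}]
Let $B$ be the union of the destabilizing hypersurfaces. There are infinitely many critical hypersurfaces outside $B$. By \eqref{eq:persist}, the number of components of $\Crit(f^L)$ tends to infinity with $L$. So Proposition~\ref{prop:quantitative} applies. The lower bound $\delta_n\geq C_0^{-1}\lambda^n$ was noted after \eqref{eq:submult}.
\end{proof}

\subsection{Proofs of Theorem~\ref{thm:polynomial} and Corollary~\ref{cor:polynomial}}

Here $X=\bP^d$, so $h^{1,1}=1$. The hyperplane at infinity $H_\infty$ is the only hypersurface that can be destabilizing. Write $J_n$ for the Jacobian determinant of $f^n$, so that
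\begin{equation}\label{eq:Jacobian}
J_{n+1}=(J_1\circ f^n)\,J_n=(J_n\circ f)\,J_1.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:polynomial}]
The lower bound holds because $(\delta_n)$ is submultiplicative. Let $S_n$ be the set of irreducible factors of $J_n$, up to scalars. By hypothesis and \eqref{eq:Jacobian},
\[
\varnothing\neq S_1\subseteq S_2\subseteq\cdots.
\]
If $\#S_{d+2}\geq d+2$, then Proposition~\ref{prop:quantitative} applies with $B=H_\infty$, $L=d+2$ and $\Lambda=de$, and we are done.

Otherwise $S_j=S_{j+1}$ for some $j\leq d+1$. Write $S_j=\{P_1,\ldots,P_r\}$, where $r\leq d+1$. By \eqref{eq:Jacobian},
\[
P_i\circ f=b_i\prod_{l=1}^rP_l^{a_{il}},\qquad b_i\in\bk^*,\quad a_{il}\geq0.
\]
The degrees of the $P_i$ and the integers $a_{il}$ are bounded in terms of $d$ and $e$. No row of $(a_{il})$ vanishes, since $f$ is dominant.

Choose a minimal nonempty set $I$ of indices such that $a_{il}=0$ whenever $i\in I$ and $l\notin I$. The nonnegative matrix $A\coloneqq(a_{il})_{i,l\in I}$ is then irreducible. By the Perron--Frobenius theorem, it has a strictly positive eigenvector, with eigenvalue $\rho>0$. Hence, for $i\in I$,
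\[
\deg(P_i\circ f^n)=\sum_{l\in I}(A^n)_{il}\deg P_l\asymp\rho^n.
\]
Only finitely many matrices $A$ can occur, so the implied constants depend only on $d$ and $e$. By Lemma~\ref{lem:one-function} and \eqref{eq:submult}, we get $\delta_n\asymp\rho^n$ with the same uniformity. In particular $\rho=\lambda$.
\end{proof}

\begin{lemma}\label{lem:Keller}
If a polynomial map $g\colon\bA^d\to\bA^d$ has constant nonzero Jacobian determinant, then $\deg_d(g)\leq\deg_{d-1}(g)$.
\end{lemma}

\begin{proof}
Let $p,q\colon Y\to\bP^d$ be the projections from a resolution of the graph of $g$. The form $\omega\coloneqq\mathrm{d}x_1\wedge\dots\wedge\mathrm{d}x_d$ has a pole of order $d+1$ along $H_\infty$, and $q^*\omega$ is a constant multiple of $p^*\omega$. Let $E\subseteq Y$ be a prime divisor with $q(E)=H_\infty$. A local computation gives
\[
\ord_E(q^*\omega)=-d\ord_E(q^*H_\infty)-1,\qquad
\ord_E(p^*\omega)\geq-d\ord_E(p^*H_\infty)-1.
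\]
Hence $\ord_E(q^*H_\infty)\leq\ord_E(p^*H_\infty)$. The other components of $q^*H_\infty$ have zero intersection with $(q^*H)^{d-1}$. Therefore
\[
\deg_d(g)=\bigl(q^*H_\infty\cdot(q^*H)^{d-1}\bigr)\leq\bigl(p^*H_\infty\cdot(q^*H)^{d-1}\bigr)=\deg_{d-1}(g).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:polynomial}]
If $J_1$ is constant, then Lemma~\ref{lem:Keller}, applied to the iterates, gives $\lambda_d(f)\leq\lambda_{d-1}(f)$. Part (1) is immediate from Theorem~\ref{thm:polynomial}. For (2), a primitive map satisfies
\[
\delta_{m+n}\geq\lambda^{m+n}\geq C_{d,e}^{-2}\,\delta_m\delta_n.
\]
For (3), the Khovanskii--Teissier inequalities give $\deg_i(f^n)\leq\delta_n^i\leq C_{d,e}^i\,\lambda_i(f)^n$. The lower bound follows from the submultiplicativity of $\deg_i$ up to a constant \cite{DS05,Dang20}. Finally, if $\lambda_d(f)=\lambda^d>1$, then log-concavity gives $\lambda_i(f)=\lambda^i$ for all $i$. In particular $\lambda_d(f)>\lambda_{d-1}(f)$, so (3) applies in every codimension.
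\end{proof}

\subsection{Proof of Theorem~\ref{thm:uniform}}

We may assume that $g$ is nonconstant. Let $N$ be the nef class obtained by pulling back a hyperplane under $g$. Then $\deg(g\circ f^n)=\deg f^{n*}N>0$. By Theorem~\ref{thm:rational} we have $\delta_n\asymp\lambda^n$, so the upper bound follows from \eqref{eq:submult}. It remains to prove that
\begin{equation}\label{eq:uniform-lower}
\deg f^{n*}N\geq c\,\delta_n\deg N
\end{equation}
with $c>0$ independent of $g$ and $n$.

Let $B$ be the divisorial part of $X\setminus U$. Conditions (i)--(iii) hold for large $L$. The number of components of $\Crit(f^n)$ tends to infinity, so $\delta_n\to\infty$ by \eqref{eq:crit-upper}. Fix $n_0$ such that $\delta_n\geq C_1$ for all $n\geq n_0$.

Let $n\geq n_0$. Put $\kappa\coloneqq2\Lambda$ and
\[
t\coloneqq\frac{\delta_n}{\deg f^{n*}N},\qquad
M\coloneqq H+t\sum_{j=0}^{s}\kappa^{-j}f^{j*}N.
\]
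By \eqref{eq:submult}, $f^{(s+1)*}N\leq C_0\deg(N)\Lambda^{s+1}H$. We can therefore take $s$ so large that $t\kappa^{-s}f^{(s+1)*}N\leq\Lambda H$. Then
\[
f^*M\leq\Lambda H+\kappa(M-H)+\Lambda H=\kappa M.
\]
Moreover $(M^d)\geq t\deg N$. Applying \eqref{eq:submult} to $f^{n*}N$, and using $C_0\delta_j\leq d\Lambda^j$, we find
\[
\deg f^{n*}M\leq\delta_n+t\sum_{j=0}^s\kappa^{-j}C_0\delta_j\deg f^{n*}N\leq(2d+1)\,\delta_n.
\]

The maps $g\circ f^j$ are regular on $U$, so $M$ is carried by a model $Y$ that is isomorphic to $X$ over $U$. This model satisfies the hypothesis of Lemma~\ref{lem:negative}. If $f|_U$ is quasi-finite, then $f^n(E)$ is a hypersurface for each $E\not\subseteq B$. In that case every model satisfies the hypothesis, and $g$ may be any rational map.

Pull back \eqref{eq:adjoint} for the class $M$ by $f^n$ and take degrees. This gives
\[
c_1\delta_n\leq\frac{2d^2\kappa^{d-1}}{(t\deg N)^{1/d}}\,(2d+1)\,\delta_n.
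\]
So $t\deg N$ is bounded independently of $g$ and $n$, which is \eqref{eq:uniform-lower} for $n\geq n_0$. For $n<n_0$, it follows from the case $n=n_0$ and the inequality $\deg f^{n_0*}N\leq C_0\delta_{n_0-n}\deg f^{n*}N$. \qed

\section{Further consequences and sharpness}\label{sec:further}

\subsection{Height growth}

Let $h$ be the absolute logarithmic height on $\bP^d(\overline\bQ)$, and put $h^+\coloneqq\max\{h,1\}$. Kawaguchi and Silverman \cite{KS16} conjectured that $h^+(f^n(x))^{1/n}\to\lambda_1(f)$ when the orbit of $x$ is Zariski dense. The upper bound is known \cite{Matsuzawa20}; see \cite{HS26} for a sharper form. An orbit is \emph{generic} if it visits each proper closed subset only finitely many times. The dynamical Mordell--Lang conjecture predicts that every dense orbit is generic.

We recall Vojta's conjecture \cite[Conjecture~3.4.3]{Vojta87}. Let $Z$ be a smooth projective variety over a number field $K$, let $\Delta$ be a possibly empty simple normal crossing divisor, let $A$ be a big divisor, let $S$ be a finite set of places, and let $\epsilon>0$. The conjecture asserts that
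\begin{equation}\label{eq:Vojta}
h_{K_Z+\Delta}(x)\leq N_S(\Delta,x)+\epsilon\,h_A(x)+O(1)
\end{equation}
for all $x\in Z(K)$ outside a proper closed subset. Here $N_S(\Delta,x)$ is the sum of the local heights of $\Delta$ at the places outside $S$. The following is the only conditional statement of this paper.

\begin{corollary}\label{cor:Vojta}
Assume Vojta's conjecture. Let $f\colon\bA^d\to\bA^d$ be a primitive dominant polynomial map over $\overline\bQ$ with infinitely many critical hypersurfaces. If $x_0\in\bA^d(\overline\bQ)$ has a generic orbit, then
\[
\lim_{n\to\infty}h^+(f^n(x_0))^{1/n}=\lambda_1(f).
\]
\end{corollary}

\begin{proof}
We first show that $V_L\coloneqq\{J_L\neq0\}\subseteq\bA^d$ is of log general type for large $L$. Let $F_L$ be the field generated by the ratios of nonzero logarithmic $d$-forms of $V_L$. Both the inclusion and $f$ map $V_{L+1}$ to $V_L$, so $\bigcup_LF_L$ is a field stable under $f^*$.

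The irreducible factors of the $J_n$ also generate an $f^*$-stable field, by \eqref{eq:Jacobian}. By primitivity, we can choose algebraically independent factors $P_1,\ldots,P_d$. Let $P_0$ be another factor, and write $\mathrm{d}\log P_0=\sum\phi_i\,\mathrm{d}\log P_i$. The residue along $P_0=0$ shows that some $\phi_i$ is nonconstant. By Cramer's rule it belongs to some $F_L$. Primitivity now gives $\trdeg F_L=d$ for large $L$.

Fix such an $L$, and a compactification $Z$ of $V_L$ that dominates $\bP^d$ and has simple normal crossing boundary $\Delta$. Then $K_Z+\Delta$ is big. Choose $K$ and $S$ such that $f$ and $x_0$ are $S$-integral and $Z$ is defined over $K$. For a point $x\in V_L$ of the orbit, put
\[
\nu(x)\coloneqq-\sum_{v\notin S}\log|J_L(x)|_v,
\]
with the normalization used for $h$. Since $x$ is $S$-integral, $N_S(\Delta,x)\leq\nu(x)+O(1)$. So \eqref{eq:Vojta} gives a constant $c>0$ such that
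\[
\nu(x)\geq3c\,h(x)-O(1).
\]
This inequality and those below hold for all but finitely many points $x$ of the orbit, because the orbit is generic.

Fix $m\geq1$. Let $Y$ be a resolution of the graph of $f^m$ that is an isomorphism over $\bA^d$. Let $Y'$ be a model, also an isomorphism over $\bA^d$, on which $f^L$ extends to a morphism $g\colon Y'\to Y$. Then $K_{Y'}\sim g^*K_Y+R$, where $R$ is effective and restricts to $\operatorname{div}(J_L)$ on $\bA^d$. Hence $h_R(x)\geq\nu(x)-O(1)$. Also, \eqref{eq:Vojta} with empty boundary gives $h_{K_{Y'}}(x)\leq c\,h(x)+O(1)$. For $y\coloneqq f^L(x)$, we obtain
\[
h_{K_Y}(y)\leq-2c\,h(x)+O(1)\leq-\frac{2c}{\delta_L}\,h(y)+O(1).
\]
Put $\epsilon\coloneqq c/(2\delta_L)$. Adding $\epsilon H$ to the class of Theorem~\ref{thm:canonical} gives a big class, whose height is bounded below outside a proper closed subset. It follows that
\[
h(f^m(y))\geq2c'\delta_m\,h(y)-O(1),
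\]
where $c'>0$ does not depend on $m$.

By Northcott's theorem, the heights along the orbit tend to infinity. Hence
\[
h(f^{n+m}(x_0))\geq c'\delta_m\,h(f^n(x_0))
\]
for all large $n$. Thus $\liminf_nh^+(f^n(x_0))^{1/n}\geq(c'\delta_m)^{1/m}$, and the right-hand side tends to $\lambda$ as $m\to\infty$. The upper bound is \cite[Theorem~1.4]{Matsuzawa20}.
\end{proof}

\subsection{The hypotheses}\label{subsec:sharpness}

Primitivity cannot be dropped. The skew product $f(x,y)=(x^2+1,\,xy^2+1)$ has infinitely many critical curves, and $\deg_1(f^n)=(n+2)2^{n-1}$.

The assumption on critical hypersurfaces cannot be dropped from Theorem~\ref{thm:uniform}. If $f$ is a H\'enon automorphism of the plane, which is primitive, then $g=f^{-n}$ violates the lower bound.

We do not know whether the Jacobian hypothesis in Theorem~\ref{thm:polynomial}, or the two hypotheses on hypersurfaces in Theorem~\ref{thm:rational}, are needed for purely exponential growth. In Theorem~\ref{thm:rational} they enter only through Lemma~\ref{lem:negative}. In particular, our results do not cover polynomial automorphisms. Nor do they determine the polynomial factor of a map that does preserve a fibration. This leaves the following question.

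\begin{question}
Does every primitive dominant rational self-map in characteristic zero satisfy $\deg_1(f^n)\asymp\lambda_1(f)^n$?
\end{question}

\end{document}
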